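\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{graph}

\begin{document}

\title[Beyond field summands]{Calabi quasimorphisms and boundary depth beyond field summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed simply connected monotone symplectic manifold, we prove that the spectral number of a primitive idempotent in quantum homology is a quasimorphism whenever the corresponding summand satisfies a regularity condition at the $A_\infty$ level. The summand need not be a field. If all summands are regular, then the boundary depth is uniformly bounded. Every isolated critical point of the potential of a monotone Lagrangian torus, however degenerate, gives a regular summand, while over $\mathbb{C}$ a non-isolated critical point makes the quasimorphism property fail for some summand. It follows that the boundary depth is bounded on every monotone toric manifold over every field. It also follows that the spectral norm of the monotone $S^2\times S^2$, which is unbounded in characteristic zero, is bounded in characteristic two.
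\end{abstract}

\maketitle

For a Morse function $f$ on a closed connected manifold $N$, the minimax values of the fundamental class and of the point class are $\max f$ and $\min f$. Their difference is a minimax value of the function $f(x)-f(y)$ on $N\times N$, whose Morse complex is $CM_*(f)\otimes CM_*(-f)$. This function vanishes on the diagonal. If its Morse complex could be assembled from finitely many copies of the complex of the diagonal, by a recipe independent of $f$, then $\max f-\min f$ would be bounded. In Morse theory there is of course no such recipe. In Floer theory there sometimes is one, and the purpose of this paper is to find it and draw the consequences.

Let $(M,\omega)$ be a closed symplectic manifold, let $e$ be an idempotent in its quantum homology, and let $c(e,\cdot)$ be the associated spectral number on $\widetilde{Ham}(M)$. Entov and Polterovich \cite{EP03,EP08} discovered that if the summand cut out by $e$ is a \emph{field}, then
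\begin{equation}\label{key}
\sup_{\phi}\big(c(e,\phi)+c(e,\phi^{-1})\big)<\infty .
\end{equation}
This bound turns the homogenization of $c(e,\cdot)$ into a Calabi quasimorphism, and so produces a symplectic quasi-state \cite{EP06}. Its proof rests on a duality for spectral numbers, which Usher \cite{U10} established without any rationality assumption on $\omega$. Usher remarks there that the field hypothesis appears to be necessary for results of this kind. The same hypothesis governs the other invariant studied in \cite{U10}, the boundary depth. This is known to be bounded when quantum homology is a field, by Kislev and Shelukhin \cite{KiS}, or a sum of fields, by Shelukhin \cite{Sh1}.

We show that both bounds have a different cause, which is invisible in the ring structure alone. Quantum homology is the cohomology of an $A_\infty$ algebra, namely the Floer algebra of the diagonal. A ring with nilpotent elements can be the cohomology of an $A_\infty$ algebra that is \emph{regular}, in the sense that all of its finite-dimensional modules are perfect. In Definition \ref{regdef} we use this property to define regular idempotents. The units of field summands are regular, and there are many others.

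\begin{mainthm}
Let $M$ be closed, simply connected and monotone, and work over an algebraically closed field of any characteristic.
\begin{itemize}
\item[(a)] Every regular primitive idempotent satisfies \eqref{key}, and so defines a Calabi quasimorphism and a symplectic quasi-state.
\item[(b)] If all primitive idempotents are regular, then the boundary depth is bounded on $Ham(M)$.
\item[(c)] Every isolated critical point of the potential of a monotone Lagrangian torus in $M$ determines a regular primitive idempotent.
\item[(d)] Over $\mathbb{C}$, if the potential of some monotone Lagrangian torus has a non-isolated critical point, then the conclusion of {\rm(a)} fails for some primitive idempotent.
\end{itemize}
\end{mainthm}

For summands detected by tori, then, the dividing line runs between isolated and non-isolated critical points. Nondegeneracy, which is what the field hypothesis asks for, plays no role.

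\begin{maincor}
On every closed monotone toric manifold the boundary depth is bounded over every field. If $M$ is a monotone product of projective spaces $\mathbb{C}P^{n_i}$ with each $n_i+1$ a power of the prime $p$, then the spectral norm of $M$ is bounded over $\mathbb{F}_p$.
\end{maincor}

The first statement applies to the toric Fano fourfold of Ostrover and Tyomkin \cite{OT}, whose quantum homology over $\mathbb{C}$ is not semisimple. So bounded boundary depth does not characterize semisimplicity. The second applies to $S^2\times S^2$ in characteristic two, where the quantum homology has no field summand at all. In characteristic zero this manifold contains disjoint heavy sets \cite{ElP,FOOO19}, and its spectral norm is unbounded. Thus boundedness of the spectral norm depends on the field. Kawamoto and Shelukhin \cite{KaS} had found a difference of this kind between fields and the ring $\mathbb{Z}$.

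The usual response to a lack of semisimplicity is to deform the product. This gives Calabi quasimorphisms on all toric manifolds \cite{U11,FOOO19}, and bounds a deformed boundary depth \cite{BX}. Those results concern different Floer complexes, and one cannot in general pass back to the undeformed ones. For instance, the monotone cubic surface has generically semisimple big quantum homology, but it contains a torus with potential $(1+x+y)^3/xy-6$ \cite{PT}, to which (d) applies.

Several ingredients of the proof come from earlier work. The idea of bounding a complex through its tensor product with its dual appears in the work of Guillermou and Vichery on Viterbo's conjecture \cite{GV}; see also \cite{Sh2}. Biran and Cornea \cite{BC} derived spectral bounds from twisted complexes, using the estimates of \cite{BCS}. That smooth subcategories of a Fukaya category split off is the principle of automatic generation of Ganatra \cite{Ga} and Sanda \cite{Sa}. Evans and Lekili \cite{EL} built products of toric fibers out of copies of the diagonal. The new step is to apply the splitting principle to the map that exchanges the two factors of $M\times M$.

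Our answer to the question of when \eqref{key} holds is not complete. We treat only monotone manifolds, and we do not prove that regularity is necessary. A general converse should include the conjecture that symplectically aspherical manifolds have infinite spectral diameter (see \cite{JK}), about which we say nothing.

There are two sections. Section \ref{form} fixes the setting, states the main estimate (Theorem \ref{main}) and the criterion for tori (Theorem \ref{torus}), and deduces from them everything announced above. Section \ref{proofs} proves these two theorems.

\section{Formalism and statements of main results}\label{form}

\subsection{Monotone Floer complexes}\label{levels}

Throughout, $k$ is an algebraically closed field and $(M^{2n},\omega)$ is closed and simply connected, with $[\omega]=2\kappa c_1$ for some $\kappa>0$. We write $QH(M)$ for quantum homology over $k$, with the Novikov variable set equal to $1$. It is a finite-dimensional $\mathbb{Z}/2$-graded algebra. Let $\Lambda$ be the universal Novikov field over $k$, with variable $T$. Multiplying classes of dimension $j$ by $T^{\kappa(j-2n)}$ identifies $QH(M)\otimes\Lambda$ with the usual quantum homology over $\Lambda$. The two rings have the same idempotents.

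Suppose that a finite-dimensional $k$-vector space has a basis whose elements $x$ carry real numbers $\ell(x)$, called \emph{levels}. We put $\ell(\sum a_xx)=\max\{\ell(x)\mid a_x\neq0\}$. A linear map $g$ between such spaces has \emph{shift at most $C$} if $\ell(gx)\leq\ell(x)+C$ for all $x$. Levels add under tensor products.

For a nondegenerate Hamiltonian $H$, let $(V(H),d)$ be the Floer complex over $k$, with basis the one-periodic orbits. Set
\[
\ell(x)=\mathcal{A}_H(\tilde x)-\kappa\,\mu(\tilde x).
\]
Here $\tilde x$ is any capping of $x$, and $\mu$ is the Conley--Zehnder index, normalized so that the fundamental class has degree zero. By monotonicity $\ell(x)$ does not depend on the capping. In terms of the generators $T^{\kappa\mu(\tilde x)}\tilde x$, the usual filtered Floer complex over $\Lambda$ is
\begin{equation}\label{scalars}
\big(V(H)\otimes\Lambda,\ T^\kappa d\big),\qquad \ell(T^\lambda x)=\ell(x)-\lambda .
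\end{equation}
Identify the homology of $V(H)$ with $QH(M)$ by the PSS map. For $0\neq a\in QH(M)$, let $\ell_H(a)$ be the least level of a cycle representing $a$. By \eqref{scalars}, the spectral number of $a=\sum T^\lambda a_\lambda\in QH(M)\otimes\Lambda$ is
\begin{equation}\label{cformula}
c(a,H)=\max_\lambda\big(\ell_H(a_\lambda)-\lambda\big).
\end{equation}

\subsection{Fukaya categories}\label{fuk}

We use the monotone Fukaya category in its standard form \cite{Se,She}, with the conventions for products and signs of \cite{WW,WWo} (compare \cite{EL}). Let $X$ be closed, simply connected and monotone, with a fixed background class in $H^2(X;\mathbb{Z}/2)$. A \emph{brane} is a closed connected monotone Lagrangian with an orientation, a relative spin structure and a rank one local system over $k$. The following standard facts are what we need.

\smallskip\noindent\textbf{(F1)} The branes whose weighted count of Maslov index two discs vanishes are the objects of a $\mathbb{Z}/2$-graded, cohomologically unital $A_\infty$ category with finite-dimensional morphism spaces. Its split-closed derived category satisfies Poincar\'e duality: the total morphism space $\Hom^*(K,K')$ is dual to $\Hom^*(K',K)$.

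\smallskip
We write $\langle K\rangle$ for the thick subcategory generated by an object $K$. It consists of the summands of twisted complexes of copies of $K$. We write $\End(K)$ for the $A_\infty$ algebra of endomorphisms of $K$.

The remaining facts concern $X=N\times N^-$, where $N$ is $M$ or $M\times M$ and the background class is pulled back from $w_2(N)$. They are obtained by unfolding strips in $X$ to strips or cylinders in $N$.

\smallskip\noindent\textbf{(F2)} The diagonal $\Delta_N$ is an object, and $HF(\Delta_N,\Delta_N)\cong QH(N)$ as rings. If $H$ generates $\phi$, then for suitable almost complex structures $CF(\gr\phi,\Delta_N)$ is the complex $V(H)$. On homology, $HF(\Delta_N,\Delta_N)$ acts on it by quantum multiplication.

\smallskip\noindent\textbf{(F3)} Let $\sigma\co M\times M\to M\times M$ exchange the factors. Then $\gr\sigma$ is an object, and $HF(\Delta_{M\times M},\gr\sigma)\cong QH(M)$. On either side, the class $a\otimes b\in QH(M\times M)$, with $a$ and $b$ even, acts as multiplication by $a*b$.

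\smallskip\noindent\textbf{(F4)} Let $L\subset N$ be a monotone torus with potential $W\co\Hom(H_1(L),k^*)\to k$. Then the torus $L\times L\subset X$ has potential $W(z)-W(w)$, in the coordinates in which $(z,w)$ stands for the local system $z\boxtimes w^{-1}$. If $\mathbb{L}_\rho$ is the brane with $z=w=\rho$, then $HF(\mathbb{L}_\rho,\Delta_N)\cong HF((L,\rho),(L,\rho))$ as $QH(N)$-modules. This group is nonzero if $\rho$ is a critical point of $W$.

\subsection{Regular idempotents}

An idempotent $f\in QH(N)$ determines a summand $\Delta_f$ of $\Delta_N$. The algebra $\End(\Delta_f)$ has cohomology $f*QH(N)$. If $e\in QH(M)$ is primitive, then $e*QH(M)$ is local with residue field $k$, so $e\otimes e\in QH(M\times M)$ is primitive as well.

\begin{definition}\label{regdef}
A $\mathbb{Z}/2$-graded $A_\infty$ algebra with finite-dimensional cohomology is \emph{regular} if every right module with finite-dimensional cohomology is perfect. A primitive idempotent $e\in QH(M)$ is \emph{regular} if $\End(\Delta_{e\otimes e})$ is regular.
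\end{definition}

\begin{remark}
If $e*QH(M)$ is a field, then it equals $k$. So $\End(\Delta_{e\otimes e})\simeq k$, and $e$ is regular. More generally, homologically smooth algebras are regular, and smoothness is preserved by tensor products. Given a K\"unneth formula at the $A_\infty$ level, as in \cite{Am}, it is therefore enough that $\End(\Delta_e)$ be smooth. We have stated the definition on $M\times M$ so that no such formula is needed.
\end{remark}

For each primitive idempotent $e$, fix a cycle in $CF(\Delta_M,\Delta_M)$ representing it. By (F2), multiplication by this cycle is a chain map
\[
\ep_e\co V(H)\to V(H).
\]
We count the relevant triangles with a Hamiltonian perturbation that is fixed independently of $H$, as in Section \ref{uniform}. The main estimate says that, up to a controlled homotopy, $\ep_e$ is concentrated in a window of levels of fixed width.

\begin{theorem}\label{main}
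Let $e$ be a regular primitive idempotent. There is a constant $C$ such that, for every $H$ in a $C^\infty$-open and dense set of nondegenerate Hamiltonians, there exist a real number $s(H)$, a chain map $\pi\co V(H)\to V(H)$ and a linear map $h\co V(H)\to V(H)$ with the following properties.
\begin{itemize}
\item[(i)] $\ep_e-\pi=dh+hd$, and $h$ has shift at most $C$.
\item[(ii)] $\ell(\pi x)\leq s(H)+C$ for all $x$.
\item[(iii)] $\pi x=0$ whenever $\ell(x)<s(H)-C$.
\end{itemize}
\end{theorem}

Spectral numbers and boundary depth are continuous in $H$. So in the next two corollaries we may assume that $H$ lies in this dense set.

\subsection{Spectral numbers}

\begin{cor}\label{qm}
A regular primitive idempotent $e$ satisfies \eqref{key}. Consequently
\[
\mu_e(\phi)=-\operatorname{vol}(M)\lim_{m\to\infty}\frac{c(e,\phi^m)}{m}
\]
is a Hofer-Lipschitz Calabi quasimorphism on $\widetilde{Ham}(M)$, and $\zeta_e(F)=\lim_{m\to\infty}c(e,mF)/m$ is a symplectic quasi-state.
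\end{cor}

\begin{proof}
Write $s=s(H)$. Let $0\neq a\in e*QH(M)$, and let $x$ be a cycle representing $a$. By (i), $\pi x$ represents $e*a=a$. Hence $\ell_H(a)\leq s+C$ by (ii). Also $\pi x\neq0$, so $\ell(x)\geq s-C$ by (iii). Thus $|\ell_H(a)-s|\leq C$. For $a=\sum T^\lambda a_\lambda$, put $v(a)=\max\{-\lambda\mid a_\lambda\neq0\}$. Then \eqref{cformula} gives
\begin{equation}\label{window}
|c(a,H)-s-v(a)|\leq C\qquad\text{for all }\ 0\neq a\in e*QH(M)\otimes\Lambda .
\end{equation}

Let $\Pi(a,b)$ be the coefficient of $T^0$ in the intersection pairing of the usual quantum homology over $\Lambda$. It satisfies $\Pi(a,b)=\Pi(1,a*b)$. Let $\bar H$ generate the inverse isotopy. Duality for spectral numbers \cite{EP03,U10} states that
\[
c(e,\bar H)=-\inf\{c(b,H)\mid\Pi(e,b)\neq0\}.
\]
If $\Pi(e,b)\neq0$, then $e*b$ contains the point class with a nonzero $T^0$ coefficient. In the normalization of Section \ref{levels} this means that $v(e*b)\geq-2n\kappa$. The triangle inequality and \eqref{window} now give
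\[
c(b,H)\geq c(e*b,H)-c(e,0)\geq s-C-2n\kappa-c(e,0).
\]
Since $c(e,H)\leq s+C$, we obtain \eqref{key}, with the bound $D=2C+2n\kappa+c(e,0)$.

The rest is the argument of \cite{EP03}. By the triangle inequality and \eqref{key},
\[
c(e,\phi\psi)\leq c(e,\phi)+c(e,\psi)\leq c(e,\phi\psi)+c(e,\psi^{-1})+c(e,\psi)\leq c(e,\phi\psi)+D .
\]
So $c(e,\cdot)$ is a quasimorphism. The Calabi, Lipschitz, monotonicity and normalization properties of the homogenization hold for every idempotent \cite{EP06,En}. A homogeneous quasimorphism is additive on commuting elements, so $\zeta_e$ is linear on Poisson commuting functions.
\end{proof}

\subsection{Boundary depth}

The boundary depth $\beta(H)$ is the infimum of the numbers $b$ such that every boundary $x$ in the complex \eqref{scalars} has a primitive of level at most $\ell(x)+b$.

\begin{cor}\label{depth}
If every primitive idempotent of $QH(M)$ is regular, then $\beta$ is bounded on $Ham(M)$.
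\end{cor}

\begin{proof}
Let $e_1,\ldots,e_r$ be the primitive idempotents. Apply Theorem \ref{main} to each of them, obtaining $\pi_i$ and $s_i$. The map $\sum\ep_{e_i}$ is multiplication by a fixed cycle representing the unit. It is homotopic to the identity through a homotopy whose shift is bounded independently of $H$ (Lemma \ref{bounded}). After enlarging $C$ we therefore have
\[
1-\sum_i\pi_i=dh+hd,
\]
where $h$ has shift at most $C$.

Let $x=dy$ in $V(H)$, and put $I=\{i\mid s_i-C\leq\ell(x)\}$. By (iii), $\pi_ix=0$ for $i\notin I$. Hence
\[
x=d\Big(hx+\sum_{i\in I}\pi_iy\Big).
\]
For $i\in I$, (ii) gives $\ell(\pi_iy)\leq s_i+C\leq\ell(x)+2C$. So $x$ has a primitive of level at most $\ell(x)+2C$. Applying this to each coefficient of a boundary in \eqref{scalars}, we get $\beta(H)\leq2C+\kappa$.
\end{proof}

\subsection{Lagrangian tori}

\begin{theorem}\label{torus}
Let $L\subset M$ be a monotone Lagrangian torus, and let $\rho$ be an isolated critical point of its potential. Then there is a primitive idempotent $e_\rho$ which acts as the identity on $HF((L,\rho),(L,\rho))$. It is regular, and $\langle\Delta_{e_\rho}\rangle=\langle\mathbb{L}_\rho\rangle$.
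\end{theorem}

\begin{cor}\label{toric}
If $M$ is toric, then every primitive idempotent is regular, and $\beta$ is bounded over every field. If $M$ is a monotone product of spaces $\mathbb{C}P^{n_i}$ with each $n_i+1$ a power of $p$, then $c(1,H)+c(1,\bar H)$ is bounded over every field of characteristic $p$.
\end{cor}

\begin{proof}
Neither $\beta$ nor $c(1,\cdot)$ changes under extension of the ground field, so we may work over $k$. Let $W$ be the potential of the monotone fiber $L$, which was computed in \cite{CO}. Over any field, $QH(M)$ is isomorphic to the Jacobian ring of $W$ \cite{Sm1}. Hence the critical points of $W$ are isolated, and there are as many of them as there are primitive idempotents.

If $e_\rho=e_{\rho'}$, then $\langle\mathbb{L}_\rho\rangle=\langle\mathbb{L}_{\rho'}\rangle$, so $HF(\mathbb{L}_\rho,\mathbb{L}_{\rho'})\neq0$. This Floer group is the limit of a spectral sequence starting from the cohomology of $L\times L$, twisted by the quotient of the two local systems. That cohomology vanishes unless $\rho=\rho'$. So the $e_\rho$ are distinct, and they exhaust the primitive idempotents. Now apply Corollary \ref{depth}.

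The potential of $\mathbb{C}P^m$ is $z_1+\cdots+z_m+(z_1\cdots z_m)^{-1}$. Its critical points are the points $(z,\ldots,z)$ with $z^{m+1}=1$. There is only one of these if $m+1$ is a power of the characteristic. The potential of the product then also has a single critical point. So the unit is primitive and regular, and Corollary \ref{qm} applies to it.
\end{proof}

The next statement is part (d) of the theorem in the introduction. The deformation used in its proof is familiar from \cite{FOOO12,FOOO19}.

\begin{prop}\label{converse}
Let $k=\mathbb{C}$. If the potential $W$ of a monotone Lagrangian torus $L\subset M$ has a non-isolated critical point, then $\mu_e$ is not a quasimorphism for some primitive idempotent $e$.
\end{prop}

\begin{proof}
The critical locus contains an algebraic curve in $(\mathbb{C}^*)^n$. A branch of this curve at infinity gives a critical point $z(\tau)$ with coordinates in $\mathbb{C}((\tau))$, whose vector of valuations $w\in H^1(L;\mathbb{Z})$ is nonzero. For small $t>0$, let $L_t$ be the parallel torus of flux $tw$ in a Weinstein neighborhood of $L$. These tori are pairwise disjoint.

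Push a regular almost complex structure forward by a $C^1$-small diffeomorphism taking $L$ to $L_t$. It still tames $\omega$, and its discs on $L_t$ correspond to the original discs on $L$. In particular all nonconstant discs have Maslov index at least two. The area of a class $A$ changes by $t\langle w,\partial A\rangle$. So the potential of $L_t$ over $\Lambda$ is $T^{2\kappa}W(T^{tw}y)$, and $y=T^{-tw}z(T^t)$ is a critical point of valuation zero. Hence $L_t$ has nonzero Floer cohomology \cite{FOOO12}, on which some primitive idempotent $e$ acts nontrivially. By \cite[Theorem 1.6]{FOOO19}, $L_t$ is then $e$-heavy, which means that $\zeta_e(F)\geq\min_{L_t}F$ for all $F$.

There are finitely many primitive idempotents, so two different tori $L_t$ and $L_{t'}$ are heavy for the same $e$. Choose $F$ equal to $1$ on $L_t$ and to $-1$ on $L_{t'}$. Then $\zeta_e(F)+\zeta_e(-F)\geq2$. If $\mu_e$ were a quasimorphism, this sum would be zero.
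\end{proof}

In particular, suppose that $k=\mathbb{C}$ and that each primitive idempotent acts nontrivially on $HF((L,\rho),(L,\rho))$ for some $\rho$. Then all the $\mu_e$ are quasimorphisms if and only if the critical points of $W$ are isolated.

\section{Proofs of Theorems \ref{main} and \ref{torus}}\label{proofs}

\subsection{Splitting}

We work in the split-closed derived category of (F1). The following lemma is the form in which we use the principle of \cite{Ga,Sa}.

\begin{lemma}\label{split}
Let $P$ be an object with $\End(P)$ regular. Then every object $K$ has a decomposition $K\cong K'\oplus K''$ with $K'\in\langle P\rangle$ and $\Hom^*(P,K'')=\Hom^*(K'',P)=0$. The summand $K'$ is nonzero if $\Hom^*(P,K)\neq0$.
\end{lemma}

\begin{proof}
Put $A=\End(P)$. The right $A$-module $\hom(P,K)$ has finite-dimensional cohomology, so it is perfect. Therefore $K'=\hom(P,K)\otimes_AP$ lies in $\langle P\rangle$. The evaluation map $K'\to K$ induces an isomorphism on $\Hom^*(P,\cdot)$. So its cone $K''$ has $\Hom^*(P,K'')=0$, and by Poincar\'e duality $\Hom^*(K'',P)=0$. It follows that $\Hom^*(K'',K')=0$. Thus the connecting morphism $K''\to K'[1]$ vanishes and the triangle splits. The last assertion is clear.
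\end{proof}

\subsection{Exchanging the factors}

From here through Section \ref{finish}, $e$ is a regular primitive idempotent, and
\[
X=(M\times M)\times(M\times M)^-,\qquad Y=\Delta_{M\times M},\qquad Y'=\gr\sigma .
\]

\begin{prop}\label{factor}
There are a twisted complex $\mathfrak{T}$ of copies of $Y'$ and closed morphisms $u\co Y\to\mathfrak{T}$ and $u'\co\mathfrak{T}\to Y$ whose composition represents $e\otimes e\in HF(Y,Y)$.
\end{prop}

\begin{proof}
Let $P=\Delta_{e\otimes e}$, a summand of $Y$. The symplectomorphism $\mathrm{id}\times\sigma$ of $X$ preserves the background class and carries $Y$ to $Y'$. It carries $P$ to a summand $P'$ of $Y'$. Then $\End(P')\simeq\End(P)$ is regular.

By (F3), $\Hom^*(P,P')\cong e*QH(M)$. This is nonzero, and by duality so is $\Hom^*(P',P)$. Lemma \ref{split}, applied to the object $P$ and the regular algebra $\End(P')$, shows that $P$ has a nonzero summand in $\langle P'\rangle$. But $P$ is indecomposable, because $e\otimes e$ is primitive. Hence $P\in\langle P'\rangle\subset\langle Y'\rangle$.

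So $P$ is a summand of a twisted complex $\mathfrak{T}$ of copies of $Y'$. Take $u$ and $u'$ to represent the compositions $Y\to P\to\mathfrak{T}$ and $\mathfrak{T}\to P\to Y$.
\end{proof}

\subsection{Uniform estimates}\label{uniform}

Proposition \ref{factor} involves no filtrations, and it involves only finitely many chains. We now pair it with a variable object $Z$, transverse to $Y$ and $Y'$, and check that the resulting maps have shifts bounded independently of $Z$. Estimates of this type are developed in \cite{BCS,BC}. We recall the argument, since the uniformity is essential.

First we assign levels. Fix a point of $X$ and a Lagrangian subspace of its tangent space. Join it to each of $Y$, $Y'$ and $Z$ by a path in the bundle of Lagrangian Grassmannians. As $X$ is simply connected, every Floer generator then has a capping, which gives it an action and a Maslov index. Its level is the action minus $\kappa$ times the index. Two cappings differ by spheres and discs, so by monotonicity the level does not depend on the capping. Changing the path to $Z$ adds one constant to all levels in $CF(Z,Y)$ and $CF(Z,Y')$. In particular, the difference between the levels of two generators of $CF(Z,K)$ is a symplectic invariant of the pair $(Z,K)$. In the situation of (F2), these levels agree with those of Section \ref{levels} up to an additive constant.

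Fix Floer data and perturbation data for the full subcategory with objects $Y$ and $Y'$. For the pairs $(Z,Y)$ and $(Z,Y')$ use the zero Hamiltonian.

\begin{lemma}\label{bounded}
The remaining perturbation data can be chosen with the following property. Let $a_1,\ldots,a_m$ be composable chains between objects $K_0,\ldots,K_m\in\{Y,Y'\}$. Then the map
\[
\mu^{m+1}(a_m,\ldots,a_1,\cdot)\co CF(Z,K_0)\to CF(Z,K_m)
\]
has shift bounded independently of $Z$. Multiplication by a fixed cycle representing the unit is homotopic to the identity, through a homotopy whose shift is bounded independently of $Z$. The same holds with $Y,Y'$ replaced by any fixed finite set of objects in any $X$ as in {\rm(F1)}.
\end{lemma}

\begin{proof}
The map counts discs with boundary labels $Z,K_0,\ldots,K_m$. Choose the Hamiltonian one-forms on these discs inductively and compatibly with gluing, and so that they vanish near the side labelled $Z$. This is possible because the two ends adjacent to that side carry the zero Hamiltonian. The boundary condition along $Z$ is then automatically satisfied, so one choice serves for all $Z$.

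The curvature of these one-forms vanishes on the strip-like ends and on the thin parts of the discs. So the integral of its uniform norm is bounded, over the whole moduli space of domains, by a constant $R_m$. Transversality for a given $Z$ is achieved by perturbing the almost complex structures and, by an arbitrarily small amount, the one-forms. We may assume that this changes $R_m$ by at most $1$.

Consider a disc that is counted, with inputs $x,x_1,\ldots,x_m$ and output $y$. Its Fredholm index is determined by $m$. By monotonicity its topological energy is therefore
\[
\ell(x)+\sum_i\ell(x_i)-\ell(y)+c_m,
\]
where $c_m$ depends only on $m$, $n$ and $\kappa$. The geometric energy is nonnegative and differs from the topological energy by at most $R_m+1$. Hence $\ell(y)\leq\ell(x)+\sum_i\ell(x_i)+c_m+R_m+1$, as required.

The standard cycle representing the unit counts discs with one output. Gluing such a disc to the triangle shows that multiplication by this cycle is homotopic to a continuation map on the strip. That map is in turn homotopic to the identity, by turning off its perturbation. Both homotopies use fixed compact families of one-forms vanishing near the side labelled $Z$, so the same estimate applies to them. Any other representative of the unit differs from the standard one by a fixed boundary, and the case $m=1$ bounds the resulting homotopy.
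\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{finish}

Fix a nondegenerate Hamiltonian diffeomorphism $\psi$ of $M$. Let $H$ generate $\phi$, and suppose that $\phi$ and $\psi\phi^{-1}$ are both nondegenerate. This is an open and dense condition on $H$. Put
\[
Z=\gr(\phi\times\psi\phi^{-1})=\{(x_1,x_2,\phi x_1,\psi\phi^{-1}x_2)\}\subset X .
\]
It is Hamiltonian isotopic to $Y$, so it is an object. In this proof, \emph{bounded} means bounded independently of $H$.

\smallskip\noindent\emph{Step 1: the complex $CF(Z,Y')$ lies in a window of bounded width.}
The symplectomorphism
\[
(x_1,x_2,y_1,y_2)\longmapsto(x_1,\phi^{-1}x_2,\phi^{-1}y_1,y_2)
\]
of $X$ preserves $Y'=\{(x_1,x_2,x_2,x_1)\}$, and it carries $Z$ to $\gr(\mathrm{id}\times\psi)$. The latter does not depend on $H$, and it meets $Y'$ transversely, at the fixed points of $\psi$. So $Z$ is transverse to $Y'$, and the differences between levels of generators of $CF(Z,Y')$ do not depend on $H$.

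The complex $U=CF(Z,\mathfrak{T})$ is, as a vector space, a direct sum of a fixed number of copies of $CF(Z,Y')$. Hence there is a real number $t$, depending on $H$, such that every nonzero element of $U$ has level within a bounded distance of $t$.

\smallskip\noindent\emph{Step 2: the tensor product.}
Let $V=V(H)$, and let $V'$ be the Floer complex of $\psi\phi^{-1}$. The Lagrangians $Y$ and $Z$ are products of Lagrangians in two copies of $M\times M^-$. Use product data for the pairs $(Y,Y)$ and $(Z,Y)$ and for the triangles with labels $Z,Y,Y$. Such data are regular if their factors are. Triangles have no moduli, so these choices are free in the inductive construction of Lemma \ref{bounded}. We then have
\[
CF(Z,Y)=V\otimes V',
\]
and we normalize the levels so that they add. The tensor square of the chosen cycle for $e$ acts on this complex as $\ep\otimes\ep'$. Here $\ep=\ep_e$, and $\ep'$ is the corresponding map of $V'$.

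The morphisms $u$ and $u'$ of Proposition \ref{factor} induce chain maps $V\otimes V'\to U$ and $U\to V\otimes V'$. Let $\Phi$ be their composition. There is a fixed chain $\eta$ whose boundary is the difference between $\mu^2(u',u)$ and our cycle for $e\otimes e$. The $A_\infty$ relations for twisted complexes give
\begin{equation}\label{homotopy}
\ep\otimes\ep'-\Phi=d\Theta+\Theta d,
\end{equation}
where $\Theta$ is, up to signs, the sum of $\mu^3(u',u,\cdot)$ and $\mu^2(\eta,\cdot)$.

Each of these maps is a finite sum of operations of the kind considered in Lemma \ref{bounded}. Their inputs are components of $u$, $u'$, $\eta$ and the differential of $\mathfrak{T}$, none of which depends on $H$. So all of these maps have bounded shift. Since $\Phi$ factors through $U$, Step 1 gives a constant $C$, independent of $H$, such that $\Theta$ has shift at most $C$ and
\begin{equation}\label{Phi}
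\ell(\Phi\xi)\leq t+C\ \text{ for all }\xi,\qquad \Phi\xi=0\ \text{ if }\ \ell(\xi)<t-C .
\end{equation}

\smallskip\noindent\emph{Step 3: removing the second factor.}
Let $w\in V'$ be a cycle of least level among those representing $e$, and put $r=\ell(w)$. We may take $w$ to be even, since passing to the even part does not raise the level. By minimality, $w$ is not the sum of a boundary and an element of level less than $r$. So there is an even linear functional $\lambda\co V'\to k$ with $\lambda(w)=1$ that vanishes on all boundaries and on all elements of level less than $r$. Define
\[
i\co V\to V\otimes V',\quad i(x)=x\otimes w,\qquad\qquad j=1\otimes\lambda\co V\otimes V'\to V .
\]
These are chain maps, with shifts at most $r$ and $-r$ respectively. The cycle $\ep'w$ represents $e*e=e$, so it is homologous to $w$, and $\lambda(\ep'w)=1$. Therefore $j\circ(\ep\otimes\ep')\circ i=\ep$.

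Now put
\[
\pi=j\Phi i,\qquad h=j\Theta i,\qquad s(H)=t-r .
\]
Composing \eqref{homotopy} with $i$ and $j$ gives $\ep-\pi=dh+hd$, and $h$ has shift at most $r+C-r=C$. This is (i). By \eqref{Phi}, $\ell(\pi x)\leq t+C-r=s(H)+C$ for all $x$, which is (ii). If $\ell(x)<s(H)-C$, then $\ell(ix)<t-C$ and so $\pi x=0$, which is (iii). \qed

\subsection{Isolated critical points}

Let $R=k[[x_1,\ldots,x_m]]$, and let $g\in R$ vanish to second order at the origin. Let $S$ be the Koszul matrix factorization of $g$ that stabilizes the residue field $k$. We use two published results.

\begin{itemize}
\item (Smith \cite{Sm2}, building on Cho, Hong and Lau \cite{CHL}.) Over any field, the Floer $A_\infty$ algebra of a monotone torus, at a critical point of its potential, is quasi-isomorphic to $\End(S)$. Here $g$ is the expansion of the potential at that point, with its constant term removed. A background class only affects the signs with which discs are counted.
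\item (Dyckerhoff \cite{Dy}.) If $g$ has an isolated singularity, then $S$ is a compact generator of the homotopy category of matrix factorizations of $g$ of arbitrary rank. The functor $\hom(S,\cdot)$ identifies this category with the derived category of $\End(S)$. Up to a shift, $\Hom^*(S,E)\cong H(E\otimes_Rk)$.
\end{itemize}

The next lemma is known (see \cite{Dy,Ta}). We include the argument to make clear that the characteristic does not matter.

\begin{lemma}\label{mf}
If the origin is an isolated critical point of $g$, then $\End(S)$ is regular, and every nonzero $E\in\langle S\rangle$ satisfies $\langle E\rangle=\langle S\rangle$.
\end{lemma}

\begin{proof}
Let $E$ be a matrix factorization, and let $\mathcal{K}(x)$ be the Koszul complex of $x_1,\ldots,x_m$. Then $E\otimes\mathcal{K}(x)$ is an iterated cone of copies of $E$. It is also a stabilization of $E\otimes_Rk$, which is a complex of vector spaces. Hence
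\begin{equation}\label{koszul}
E\otimes\mathcal{K}(x)\cong H(E\otimes_Rk)\otimes_kS .
\end{equation}
If $E\neq0$, then $H(E\otimes_Rk)\neq0$, because $S$ generates. So \eqref{koszul} shows that $S\in\langle E\rangle$, which proves the second assertion.

Differentiating the equation $d_E^2=g$ shows that each $\partial g/\partial x_i$ acts null-homotopically on $E$. As the critical point is isolated, so does each $x_i^q$, for some $q$. Therefore $E$ is a summand of $E\otimes\mathcal{K}(x_1^q,\ldots,x_m^q)$, which is an iterated cone of copies of $E\otimes\mathcal{K}(x)$. If $\Hom^*(S,E)$ is finite-dimensional, then \eqref{koszul} shows that $E\in\langle S\rangle$. This says that $\End(S)$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
We first prove a statement for $N=M$ or $N=M\times M$. Let $L\subset N$ be a monotone torus, and let $\rho$ be an isolated critical point of its potential $W$. We claim that there is a primitive idempotent $f\in QH(N)$ which acts as the identity on $HF((L,\rho),(L,\rho))$, such that $\langle\Delta_f\rangle=\langle\mathbb{L}_\rho\rangle$ and $\End(\Delta_f)$ is regular.

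The point $(\rho,\rho)$ is an isolated critical point of $W(z)-W(w)$. By (F4), Smith's theorem and Lemma \ref{mf}, the algebra $\End(\mathbb{L}_\rho)$ is regular, and every nonzero object of $\langle\mathbb{L}_\rho\rangle$ generates this subcategory. Lemma \ref{split} gives
\[
\Delta_N\cong P\oplus Q,\qquad P\in\langle\mathbb{L}_\rho\rangle,\qquad\Hom^*(\mathbb{L}_\rho,Q)=0 .
\]
Here $P\neq0$, since $HF(\mathbb{L}_\rho,\Delta_N)\neq0$ by (F4). So $\langle P\rangle=\langle\mathbb{L}_\rho\rangle$. Let $f\in QH(N)$ be the projection onto $P$, so that $P=\Delta_f$. It acts as the identity on $HF(\mathbb{L}_\rho,\Delta_N)\cong HF((L,\rho),(L,\rho))$.

Suppose that $f=f_1+f_2$, with $f_1$ and $f_2$ nonzero orthogonal idempotents. Since $QH(N)$ is graded commutative, $\Hom^*(\Delta_{f_1},\Delta_{f_2})=f_1*f_2*QH(N)=0$. This is impossible, because $\Delta_{f_1}$ generates a subcategory that contains $\Delta_{f_2}$. So $f$ is primitive.

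Finally, $\End(P)$ and $\End(\mathbb{L}_\rho)$ are the endomorphism algebras of two generators of the same thick subcategory. Their derived categories are therefore equivalent, by an equivalence that preserves both perfect modules and modules with finite-dimensional cohomology. Hence $\End(P)$ is regular, and the claim is proved.

Now let $L\subset M$ and $\rho$ be as in the theorem. The claim for $N=M$ provides $e_\rho$, with all the stated properties except regularity. Apply the claim also to the torus $L\times L\subset M\times M$, whose potential $W(z)+W(z')$ has an isolated critical point at $(\rho,\rho)$. We obtain a primitive idempotent $f\in QH(M\times M)$ with $\End(\Delta_f)$ regular. Both $f$ and $e_\rho\otimes e_\rho$ are primitive, and both act as the identity on the nonzero Floer cohomology of $(L\times L,\rho\boxtimes\rho)$. Distinct primitive idempotents have product zero, so $f=e_\rho\otimes e_\rho$. Thus $e_\rho$ is regular.
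\end{proof}

\begin{remark}
Apart from the foundations, monotonicity enters in Step 1 of Section \ref{finish}. It allows us to work over $k$, where a bound on the levels of the generators of $U$ bounds the level of every nonzero element of $U$. Over a Novikov field this is false. An extension to the general manifolds of \cite{U10} would therefore need control of the differential of $U$ as well.
\end{remark}

\end{document}
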